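\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\mathrm{Id}}

\title{Essential covers of the hypercube require $n^{1-o(1)}$ hyperplanes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An essential cover of $\{\pm1\}^n$ is a minimal cover by affine hyperplanes in which every variable occurs. We prove that every essential cover has at least $n\exp(-O(\sqrt{\log n\log\log n}))$ hyperplanes. This improves the bound $\Omega((n/\log n)^{2/3})$ of Sauermann and Xu. It matches the construction of Linial and Radhakrishnan up to a factor $n^{o(1)}$. The main ingredient is a plank theorem that controls the resulting point in many prescribed directions at once. We prove it with a random walk that terminates because of a local-time inequality.
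\end{abstract}

\maketitle

\section{Introduction}

Hyperplanes $h_i=\{x\in\R^n:\ip{v_i,x}=\mu_i\}$, $i\in[k]$, form an \emph{essential cover} of $\{\pm1\}^n$ if
\begin{itemize}
\item[(E1)] every vertex lies on some $h_i$;
\item[(E2)] for every $j\in[n]$ there is an $i$ with $v_{ij}\neq0$;
\item[(E3)] every $h_i$ contains a vertex that lies on none of the other hyperplanes.
\end{itemize}
Let $e(n)$ be the smallest size of an essential cover.

Linial and Radhakrishnan \cite{LR} introduced this notion and proved $\Omega(\sqrt n)\le e(n)\le\lceil n/2\rceil+1$. The lower bound was raised to $\Omega(n^{0.52})$ by Yehuda and Yehudayoff \cite{YY}, and to $\Omega(n^{5/9}/(\log n)^{4/9})$ by Araujo, Balogh and Mattos \cite{ABM}. The best previous bound that we know of is
\[
e(n)\ge 10^{-2}\,n^{2/3}/(\log n)^{2/3},
\]
due to Sauermann and Xu \cite{SX}. Linear bounds are known for covers with nonnegative coefficients \cite{Sax}, and under a different, pointwise nondegeneracy condition \cite{SX2}.

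We determine the exponent of $e(n)$.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$,
\[
e(n)\ge n\exp\bigl(-15\sqrt{\log n\,\log\log n}\bigr).
\]
In particular, $e(n)=n^{1-o(1)}$.
\end{theorem}

We do not settle whether $e(n)=\Theta(n)$.

The main new ingredient is the following plank theorem. Throughout, a negative power of a positive semidefinite matrix is taken on its range and is zero on its kernel.

\begin{theorem}\label{thm:plank}
Let $n$ be sufficiently large and let $k\le n$. Let $u_1,\dots,u_k\in\R^d$ be unit vectors, and put $B=\sum_i u_iu_i^T$. Let $\mu_1,\dots,\mu_k\in\R$, and let $c_1,\dots,c_n\in\R^d$ have norm at most $1$. Then there is $x\in\R^d$ with
\[
|\ip{u_i,x}-\mu_i|\ge1\quad(i\in[k])
\qquad\text{and}\qquad
|\ip{c_j,B^{-1}x}|\le H\quad(j\in[n]),
\]
where $H=\exp(7\sqrt{\log n\log\log n})$.
\end{theorem}

\subsection*{Method and related work}
The overall plan is that of \cite{YY,ABM,SX}: pass to a face of the cube, find a point of the face that is far from the hyperplanes, and round it to a vertex. We divide the rows into three types, as in \cite{SX}. Those papers find the point by Bang's lemma \cite{Bang}, whereas we use Theorem~\ref{thm:plank}.

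For the related problem of slicing all edges of the cube, Xie \cite{Xie} recently proved a lower bound of $n^{8/9}/(\log n)^{O(1)}$. That preprint is also listed under a title announcing $n^{1-o(1)}$; we have consulted only the version with exponent $8/9$. Our choice of the face in Section~\ref{sec:face} is a simplified form of one of the matrix potentials in \cite{Xie}. The idea of measuring the rounding error with the resulting matrix $B$ also comes from there.

We know of no way to deduce a bound on $e(n)$ from a slicing bound. In the slicing problem, a hyperplane whose normal vanishes on a face is harmless, so coordinates can be fixed randomly and adaptively, as in \cite{Xie}. In a cover, such a hyperplane may contain the whole face. We therefore choose the free coordinates once, before the offsets are known, and handle all hyperplanes without fixing further coordinates. Theorem~\ref{thm:plank} makes this possible.

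The walk in Section~\ref{sec:walk} is in the spirit of resampling algorithms \cite{MT}, and its analysis is a discrete version of Tanaka's formula for local time. The rounding in Section~\ref{sec:round} is related to randomized nearest-plane rounding \cite{Klein} and to the self-balancing walk \cite{ALS}.

\subsection*{Conventions}
Throughout, $n$ is sufficiently large, logarithms are natural, and
\[
L=\log n.
\]
Vector norms are Euclidean unless marked otherwise. We write $P_W$ for the orthogonal projection onto a subspace $W$, and $\preceq$ for the positive semidefinite order.

We use two standard probabilistic facts.
\begin{itemize}
\item \emph{Gaussian concentration} \cite[Theorem 5.5]{BLM}. If $Z$ is a normal random variable of variance $s^2$ and $\phi$ is $1$-Lipschitz, then $\E e^{\lambda(\phi(Z)-\E\phi(Z))}\le e^{\lambda^2s^2/2}$ for all $\lambda\in\R$.
\item \emph{Azuma's inequality.} If $\xi_1,\dots,\xi_m$ are martingale differences with $|\xi_j|\le2$, then $\Pr(|\ip{w,\xi}|\ge h)\le2\exp(-h^2/(8\|w\|^2))$ for every fixed $w\in\R^m$ and $h>0$.
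\end{itemize}
Everything else is proved below.

\section{A random walk}\label{sec:walk}

The following lemma finds a point near which the hyperplanes form no dense cluster.

\begin{lemma}\label{lem:walk}
Let $I$ be an index set with $|I|\le n$, and let $a,q,M>0$. For $i\in I$ let $u_i,z_i\in\R^d$ and $\mu_i\in\R$, and suppose that
\[
\sum_{i\in I}z_iz_i^T\preceq M\,\Id .
\]
Let $\mathcal C$ be a set of at most $2n$ vectors of norm at most $1$ that contains every $u_i$. Then there is $x\in\operatorname{span}\{z_i:i\in I\}$ such that:
\begin{itemize}
\item[(a)] $|\ip{c,x}|\le100LaM/q$ for all $c\in\mathcal C$;
\item[(b)] every nonempty set $J\subseteq\{i\in I:|\ip{u_i,x}-\mu_i|<a\}$ contains an index $i$ with $\sum_{j\in J}\ip{u_i,z_j}^2<q$.
\end{itemize}
\end{lemma}

\begin{proof}
If $M<q$, then $x=0$ works. So assume $M\ge q$. Write $\ell_i(x)=\ip{u_i,x}-\mu_i$. Call a nonempty set $J\subseteq I$ a \emph{core at $x$} if every $i\in J$ satisfies
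\[
|\ell_i(x)|<a\qquad\text{and}\qquad\sum_{j\in J}\ip{u_i,z_j}^2\ge q .
\]
Thus (b) says that there is no core at $x$. Put
\[
\sigma=3a/\sqrt q,\qquad K=\lfloor144ML/q\rfloor+1\le145ML/q .
\]

Start at $x_0=0$, with a counter equal to $0$ for each index. At step $t$, stop if there is no core at $x_{t-1}$ or if some counter equals $K$. Otherwise choose a core $J_t$ by any fixed rule, add $1$ to the counter of each of its elements, and set
\[
x_t=x_{t-1}+\sigma\sum_{j\in J_t}g_{t,j}z_j ,
\]
where the $g_{t,j}$ are independent standard normal variables. There are at most $|I|K$ steps. We pad the process to this length by steps with $J_t=\emptyset$. Let $x$ be the final point, and let $N_i\le K$ be the final value of the $i$th counter. Write $\E_{t-1}$ for expectation conditional on the first $t-1$ steps.

\smallskip\noindent\emph{Concentration.}
Fix $c$ with $\|c\|\le1$. Given the past, $\ip{c,x_t-x_{t-1}}$ is a centered normal variable of variance $s_t^2=\sigma^2\sum_{j\in J_t}\ip{c,z_j}^2$. On every run,
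\[
\sum_ts_t^2=\sigma^2\sum_{j\in I}N_j\ip{c,z_j}^2\le\sigma^2KM=:V .
\]
For a $1$-Lipschitz function $\phi$, let $D_t=\phi(\ip{c,x_t})-\E_{t-1}\phi(\ip{c,x_t})$. By Gaussian concentration, $\exp\bigl(\sum_{t'\le t}(\lambda D_{t'}-\lambda^2s_{t'}^2/2)\bigr)$ is a supermartingale. Set
\[
h=2\sqrt{VL}=6a\sqrt{KML/q}.
\]
Markov's inequality with $\lambda=h/V$ gives $\Pr(\sum_tD_t\ge h)\le e^{-h^2/(2V)}=n^{-2}$.

Apply this with $\phi(s)=\pm s$ for each $c\in\mathcal C$, and with $c=u_i$ and $\phi(s)=-|s-\mu_i|$ for each $i\in I$. These are at most $5n$ events. So there is a run on which
\begin{align}
|\ip{c,x}|&\le h&&(c\in\mathcal C),\label{eq:lin}\\
\sum_t\bigl(|\ell_i(x_t)|-\E_{t-1}|\ell_i(x_t)|\bigr)&\ge-h&&(i\in I).\label{eq:abs}
\end{align}
Fix such a run. Since $h\le6\sqrt{145}\,LaM/q$, property (a) holds.

\smallskip\noindent\emph{Local time.}
Fix $i\in I$. By Jensen's inequality, the quantity
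\[
\E_{t-1}|\ell_i(x_t)|-|\ell_i(x_{t-1})|
\]
is nonnegative at every step. We claim that it is at least $a$ when $i\in J_t$. In that case the increment $Z$ of $\ell_i$ is a centered normal variable with standard deviation at least $\sigma\sqrt q=3a$. By symmetry and the triangle inequality,
\[
\E_{t-1}|\ell_i(x_t)|\ge\E_{t-1}|Z|\ge3a\sqrt{2/\pi}>2a ,
\]
while $|\ell_i(x_{t-1})|<a$. This proves the claim.

Summing over $t$ and using \eqref{eq:abs} and then \eqref{eq:lin}, we get
\[
aN_i-h\le|\ell_i(x)|-|\ell_i(0)|\le|\ip{u_i,x}|\le h .
\]
Hence $N_i\le12\sqrt{KML/q}<K$ for every $i$. The process therefore stopped because there was no core, which is (b).
\end{proof}

\section{Proof of the plank theorem}

Lemma~\ref{lem:walk} gives the same bound in all directions. Theorem~\ref{thm:plank} allows large moves only in the directions where $B$ is large. We therefore work down the spectrum of $B$ in stages, using smaller and smaller moves. The following property is carried from one stage to the next.

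\subsection{Thin families}
Let $m,\beta>0$. A family $(p_i)_{i\in I}$ of unit vectors in a subspace $E$ is \emph{$(m,\beta)$-thin} if every subspace $W\subseteq E$ satisfies
\[
\#\{i\in I:\|P_Wp_i\|\ge\beta\}\le m\dim W .
\]
This property passes to subfamilies, and it is preserved when $\beta$ increases.

\begin{lemma}\label{lem:split}
Let $(p_i)_{i\in I}$ be $(m,\beta)$-thin in $E$, with $|I|\le n$. Then $I$ can be partitioned into at most $2L$ groups with the following property. For each group $G$ there is an orthogonal projection $\Pi_G$ onto a subspace of $E$ such that the vectors $z_i=\Pi_Gp_i$, $i\in G$, satisfy
\[
\|p_i-z_i\|<\beta\qquad\text{and}\qquad\sum_{i\in G}z_iz_i^T\preceq2m\,\Id .
\]
\end{lemma}

\begin{proof}
Let $W$ be spanned by the eigenvectors of $\sum_{i\in I}p_ip_i^T$ with eigenvalue greater than $2m$. This matrix has trace $|I|$, so $\dim W\le|I|/(2m)$. By thinness, $G=\{i:\|P_Wp_i\|<\beta\}$ contains at least half of $I$. It has the required properties with $\Pi_G=P_E-P_W$. Repeat with $I\setminus G$. This produces at most $\log_2n+1\le2L$ groups.
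\end{proof}

\begin{lemma}\label{lem:count}
Let $(z_i)$ be a finite family of vectors and let $q',\eta>0$. Suppose that every nonempty set $J$ of indices contains an $i$ with $\sum_{j\in J}\ip{z_i,z_j}^2\le q'$. Then every subspace $W$ satisfies
\[
\#\{i:\|P_Wz_i\|\ge\eta\}\le2q'\eta^{-4}\dim W .
\]
\end{lemma}

\begin{proof}
Let $J$ be the set being counted, and put $Z=\sum_{i\in J}z_iz_i^T$. Removing the elements of $J$ one at a time, as the hypothesis allows, gives
\[
\tr Z^2=\sum_{i,j\in J}\ip{z_i,z_j}^2\le2q'|J| .
\]
By Cauchy--Schwarz, $\eta^2|J|\le\tr(P_WZ)\le\sqrt{\dim W}\sqrt{2q'|J|}$. The claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:plank}}
Write $\ell_i(x)=\ip{u_i,x}-\mu_i$. Put
\[
T=\Bigl\lceil\tfrac13\sqrt{L/\log L}\Bigr\rceil\le L/2,\qquad\rho=(2n)^{1/T},
\]
and for $0\le s\le T$ put
\[
m_s=L^3\rho^s,\qquad a_s=(L^9\rho)^s,\qquad\beta_s=(T-s+1)/L .
\]
Note that $1/L\le\beta_s\le1/2$ for $1\le s\le T$.

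\smallskip\noindent\emph{Classes.}
For $t\in[T]$, let $E_t$ be spanned by the eigenvectors of $B$ with eigenvalue in $(\rho^{t-1}/2,\rho^t/2]$. Since $\tr B=k\le n=\rho^T/2$, these mutually orthogonal spaces account for all eigenvalues above $1/2$.

From $u_iu_i^T\preceq B$ we get that $u_i$ lies in the range of $B$ and that $u_i^TB^{-1}u_i\le1$. Hence the component of $u_i$ belonging to the eigenvalues at most $1/2$ has squared norm at most $1/2$. So we can choose $t(i)\in[T]$ such that $\nu_i=\|P_{E_{t(i)}}u_i\|$ satisfies
\[
\nu_i^2\ge1/(2T)\ge1/L .
\]
We call $t(i)$ the \emph{class} of $i$, and we define the unit vector $p_i=P_{E_{t(i)}}u_i/\nu_i$.

For each $t$ we have $\sum_{t(i)=t}p_ip_i^T\preceq L\,P_{E_t}BP_{E_t}\preceq L\rho^t\,\Id$. Therefore $\sum_{t(i)=t}\|P_Wp_i\|^2\le L\rho^t\dim W$ for every subspace $W$, and so
\begin{equation}\label{eq:class}
(p_i)_{t(i)=t}\ \text{ is $(m_t,1/L)$-thin in $E_t$.}
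\end{equation}

\smallskip\noindent\emph{The invariant.}
We construct points $x_T=0,x_{T-1},\dots,x_0$. Let
\[
I_{s,t}=\{i:\ t(i)=t,\ |\ell_i(x_s)|<a_s\} .
\]
For $s=T,\dots,1$ we maintain the statement
\[
(*_s)\qquad(p_i)_{i\in I_{s,t}}\ \text{ is $(m_s,\beta_s)$-thin in $E_t$, for every $t\ge s$.}
\]
Statement $(*_T)$ follows from \eqref{eq:class}.

\smallskip\noindent\emph{Stage $s$.}
Let $1\le s\le T$ and assume $(*_s)$. Apply Lemma~\ref{lem:split} to each $I_{s,t}$ with $t\ge s$. This gives groups, and vectors $z_i\in E_{t(i)}$ for $i\in I:=\bigcup_{t\ge s}I_{s,t}$. Each class has at most $2L$ groups, and the spaces $E_t$ are orthogonal. Hence
\[
\sum_{i\in I}z_iz_i^T\preceq4Lm_s\,\Id .
\]
If $i$ and $j$ lie in the same group $G$, then
\begin{equation}\label{eq:sym}
\ip{u_i,z_j}=\nu_i\ip{p_i,\Pi_Gp_j}=\nu_i\ip{z_i,z_j}.
\end{equation}

Let $E=E_s\oplus\dots\oplus E_T$. Apply Lemma~\ref{lem:walk} to $I$, with offsets $\mu_i-\ip{u_i,x_s}$ and parameters
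\[
M=4Lm_s,\qquad a=a_{s-1},\qquad q=\frac{m_{s-1}}{4L^6}.
\]
For $\mathcal C$ take $u_1,\dots,u_k$ together with the vectors $\frac12\rho^{s-1}B^{-1}P_Ec_j$, $j\in[n]$. All of these have norm at most $1$. Let $\Delta_s\in E$ be the resulting vector, and put $x_{s-1}=x_s+\Delta_s$.

The bound in Lemma~\ref{lem:walk}(a) equals $1600L^8\rho\,a_{s-1}$, which is at most $a_s/2$. Therefore
\begin{equation}\label{eq:move}
|\ip{u_i,\Delta_s}|\le a_s/2\quad(i\in[k]),\qquad
|\ip{c_j,B^{-1}\Delta_s}|\le\rho^{1-s}a_s=\rho L^{9s}\quad(j\in[n]).
\end{equation}
Since $a_{s-1}\le a_s/2$, the first bound gives $I_{s-1,t}\subseteq I_{s,t}$ for all $t\ge s$.

By Lemma~\ref{lem:walk}(b) and \eqref{eq:sym}, the following holds for each $t\ge s$ and each group $G\subseteq I_{s,t}$:
\begin{equation}\label{eq:degen}
\text{every nonempty $J\subseteq G\cap I_{s-1,t}$ contains an $i$ with }\sum_{j\in J}\ip{z_i,z_j}^2\le Lq .
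\end{equation}

Suppose first that $s\ge2$. We verify $(*_{s-1})$. For $t=s-1$ it follows from \eqref{eq:class}. Let $t\ge s$, and let $W\subseteq E_t$ be a subspace. If $i\in I_{s-1,t}$ and $\|P_Wp_i\|\ge\beta_{s-1}=\beta_s+1/L$, then $\|P_Wz_i\|\ge1/L$. By \eqref{eq:degen} and Lemma~\ref{lem:count}, each group contains at most $2L^5q\dim W$ such indices. Summing over the at most $2L$ groups gives at most $4L^6q\dim W=m_{s-1}\dim W$, as required.

Now suppose that $s=1$. Then $Lq=1/(4L^2)$. On the other hand, $\|z_i\|^2=1-\|p_i-z_i\|^2\ge3/4$ for all $i\in I$. So no singleton $J$ can satisfy the inequality in \eqref{eq:degen}, and every $I_{0,t}$ is empty. Since $a_0=1$, this says that $|\ell_i(x_0)|\ge1$ for all $i\in[k]$.

\smallskip\noindent\emph{Conclusion.}
We have $x_0=\sum_{s=1}^T\Delta_s$, so \eqref{eq:move} gives $|\ip{c_j,B^{-1}x_0}|\le2\rho L^{9T}$ for all $j$. Finally,
\[
\log(2\rho L^{9T})=\log2+\frac{L+\log2}{T}+9T\log L=(6+o(1))\sqrt{L\log L}\le\log H .
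\]
Thus $x=x_0$ has both required properties. \qed

\section{Choosing a face}\label{sec:face}

The \emph{magnitude} of a nonzero real number $b$ is $\lfloor\log_2|b|\rfloor$. Put
\[
r=\lceil10L\rceil .
\]
Call a vector \emph{lacunary} if its nonzero entries have at least $2r$ distinct magnitudes. Call it \emph{active} if it is nonzero and not lacunary.

\begin{prop}\label{prop:face}
Let $v_1,\dots,v_k\in\R^n$ and $0<\eps\le1$, and suppose that $200kL^2<\eps n$. Then there are a nonempty set $N\subseteq[n]$ and positive multiples $f_i$ of the active vectors among $v_1|_N,\dots,v_k|_N$ such that $B=\bigl(\sum_if_if_i^T\bigr)^{1/2}$ satisfies
\[
f_i^TB^{-1}f_i=1\ \text{ for every $f_i$},\qquad B_{jj}\le\eps\ \text{ for every }j\in N .
\]
\end{prop}

\begin{proof}
Let $\|X\|_*=\tr(X^TX)^{1/2}=\tr(XX^T)^{1/2}$ be the nuclear norm. If $Y$ and $Y_0$ are positive semidefinite and the range of $Y$ lies in that of $Y_0$, then
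\begin{equation}\label{eq:sqrt}
\tr Y^{1/2}\le\tr Y_0^{1/2}+\tfrac12\tr\bigl(Y_0^{-1/2}(Y-Y_0)\bigr).
\end{equation}
This follows by expanding $\tr\bigl(Y_0^{-1/2}(Y^{1/2}-Y_0^{1/2})^2\bigr)\ge0$.

\smallskip\noindent\emph{The potential.}
For $N\subseteq[n]$, form a matrix $A_N$ with one row for each active $v_i|_N$. This row is $2^{-g}v_i|_N$, where $g$ is the largest magnitude in $v_i|_N$. Every row of $A_N$ has norm between $1$ and $2\sqrt n$. Define
\[
\Phi(N)=\min_{\alpha_i>0}\Bigl(\|\operatorname{diag}(\alpha)A_N\|_*-\sum_i\log\alpha_i\Bigr),
\]
with $\Phi(N)=0$ if there are no active rows. The nuclear norm is at least the norm of each row, and hence at least $\max_i\alpha_i$. So the minimum is attained.

Fix a minimizer $\alpha$. Let $X=\operatorname{diag}(\alpha)A_N$ have rows $f_i$, and let $B=(X^TX)^{1/2}$. By \eqref{eq:sqrt}, multiplying $f_i$ by $\tau>0$ increases $\|X\|_*$ by at most $\frac12(\tau^2-1)f_i^TB^{-1}f_i$. By minimality, this quantity is at least $\log\tau$ for all $\tau>0$. Comparing derivatives at $\tau=1$ gives
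\[
f_i^TB^{-1}f_i=1 .
\]
Summing over $i$ gives $\|X\|_*=\tr B\le k\le n$. Hence $\alpha_i\le n$ for all $i$, and $\Phi(N)\ge-kL$. Scaling all rows to norm $1$ shows that $\Phi(N)\le k+k\log(2\sqrt n)$. Thus
\begin{equation}\label{eq:range}
-kL\le\Phi(N)\le2kL .
\end{equation}

\smallskip\noindent\emph{Deleting coordinates.}
Start with $N=[n]$. As long as some $j\in N$ has $B_{jj}>\eps$, delete one such $j$ from $N$ and recompute $X$ and $B$. It suffices to show that fewer than $n$ deletions occur.

Say that a row \emph{changes} at a deletion if it becomes active, stops being active, or stays active while its largest magnitude drops. A row becomes active at most once. Every other change removes one of its at most $2r-1$ remaining magnitudes. So each row changes at most $2r$ times.

Consider a deletion of $j$ at which $\kappa$ rows change. We build a competitor for $\Phi(N\setminus\{j\})$ in three steps.
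\begin{itemize}
\item Delete the column $w=Xe_j$ of $X$. By \eqref{eq:sqrt} with $Y_0=XX^T$ and $Y=Y_0-ww^T$, the nuclear norm falls by at least $\frac12w^T(XX^T)^{-1/2}w=\frac12B_{jj}>\eps/2$.
\item Delete the changed rows that are present in $X$. The nuclear norm does not increase. Dropping a term $-\log\alpha_i$ raises the objective by at most $L$.
\item Insert the changed rows that are active after the deletion, scaled to norm $1$. Each raises the objective by at most $1+\log(2\sqrt n)\le2L$.
\end{itemize}
Hence $\Phi(N\setminus\{j\})\le\Phi(N)-\eps/2+3L\kappa$. By \eqref{eq:range} and $r\le11L$, the number of deletions is at most
\[
\frac2\eps\,(3kL+3L\cdot2rk)\le\frac{200kL^2}{\eps}<n .\qedhere
\]
\end{proof}

\section{Rounding}\label{sec:round}

We need a rounding that is accurate enough for the active rows and random enough for the lacunary rows.

\begin{lemma}\label{lem:round}
Let $1\le m\le n$ and $y\in[-\frac14,\frac14]^m$. Let $A$ be a symmetric $m\times m$ matrix with $A\succeq\Id$ and $A_{jj}\le1+L^{-3}$ for all $j$. Then there is a random $x\in\{\pm1\}^m$ such that:
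\begin{itemize}
\item[(a)] $\Pr(|\ip{f,x-y}|\ge1)\le n^{-2}$ for every $f\in\R^m$ with $f^TA^{-1}f\le L^{-2}$;
\item[(b)] $\Pr(\ip{v,x}=\mu)\le n^{-2}$ for every lacunary $v\in\R^m$ and every $\mu\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\delta=L^{-3}$. Take the Cholesky factorization $A^{-1}=CC^T$, where $C$ is lower triangular with positive diagonal. Let $R=C^{-1}$, so that $A=R^TR$. We have
\[
\sum_lC_{jl}^2=(A^{-1})_{jj}\le1,\qquad\sum_jR_{jl}^2=A_{ll}\le1+\delta,\qquad R_{jj}C_{jj}=1 .
\]
It follows that
\begin{equation}\label{eq:chol}
1\le R_{jj}^2\le1+\delta,\qquad\sum_{j:\,j>l}R_{jl}^2\le\delta,\qquad\sum_{l:\,l<j}C_{jl}^2\le\delta .
\end{equation}

Choose $x_1,\dots,x_m$ in order. Given the earlier signs, let
\[
b_j=R_{jj}^{-1}\sum_{l<j}R_{jl}(x_l-y_l),
\]
and let $\bar b_j$ be the point of $[-\frac14,\frac14]$ nearest to $b_j$. Choose $x_j\in\{\pm1\}$ with conditional mean $\theta_j=y_j-\bar b_j\in[-\frac12,\frac12]$.

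\smallskip\noindent\emph{Proof of (a).}
The variables $\xi_j=R_{jj}(x_j-\theta_j)$ are martingale differences with $|\xi_j|\le2$. Let $\mathcal E$ be the event that $|\sum_{l<j}C_{jl}\xi_l|\le\frac14$ for all $j$. By Azuma's inequality and \eqref{eq:chol}, $\mathcal E$ fails with probability at most $2ne^{-L^3/128}$.

Put $\zeta=R(x-y)$, so that $\zeta_j=R_{jj}(x_j-y_j+b_j)$. The $j$th coordinate of the identity $x-y=C\zeta$ gives $b_j=-\sum_{l<j}C_{jl}\zeta_l$. We claim that $\zeta=\xi$ on $\mathcal E$. Indeed, if $\zeta_l=\xi_l$ for all $l<j$, then $|b_j|\le\frac14$. Hence $\bar b_j=b_j$, and so $\zeta_j=\xi_j$.

On $\mathcal E$ we therefore have $\ip{f,x-y}=\ip{C^Tf,\xi}$, where $\|C^Tf\|^2=f^TA^{-1}f\le L^{-2}$. By Azuma's inequality again, the probability in (a) is at most $2ne^{-L^3/128}+2e^{-L^2/8}\le n^{-2}$.

\smallskip\noindent\emph{Proof of (b).}
Choose a set $Q$ of $r$ coordinates at which the entries of $v$ are nonzero and have distinct magnitudes of the same parity. Listed in decreasing order, each of their absolute values is more than twice the next. So the $2^r$ signed sums of these entries are distinct.

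Let $\pi$ be the law of $x$. Define a second law $\pi'$ by the same sequential procedure, with conditional means $\theta_j'$ as follows. For $j\in Q$, put $\theta_j'=0$. For $j\notin Q$, define $\theta_j'$ like $\theta_j$, but omit the terms with $l\in Q$ from $b_j$. Under $\pi'$, the signs in $Q$ are uniform and independent of all the other signs. So the set $F=\{x\in\{\pm1\}^m:\ip{v,x}=\mu\}$ has $\pi'(F)\le2^{-r}$.

For $j\notin Q$ and any values of the earlier signs,
\[
|\theta_j-\theta_j'|\le\gamma_j:=2\sum_{l\in Q,\ l<j}|R_{jl}| .
\]
By Cauchy--Schwarz and \eqref{eq:chol}, $\sum_j\gamma_j^2\le4r^2\delta$.

If $\omega,\omega'$ are distributions on $\{\pm1\}$ with means $\theta,\theta'\in[-\frac12,\frac12]$, then
\[
\sum_{s=\pm1}\frac{\omega(s)^2}{\omega'(s)}=1+\frac{(\theta-\theta')^2}{1-(\theta')^2}.
\]
For the conditional laws of $x_j$ under $\pi$ and $\pi'$, this is at most $5/4$ if $j\in Q$, and at most $1+2\gamma_j^2$ otherwise. Summing out the coordinates from last to first gives
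\[
\sum_x\frac{\pi(x)^2}{\pi'(x)}\le(5/4)^re^{8r^2\delta}\le2(5/4)^r ,
\]
because $r^2\delta=O(1/L)$. By Cauchy--Schwarz,
\[
\pi(F)^2\le\pi'(F)\sum_x\frac{\pi(x)^2}{\pi'(x)}\le2(5/8)^r\le n^{-4}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Let $H$ be as in Theorem~\ref{thm:plank}, and put $\eps=1/(16H^2)$. Suppose that $h_1,\dots,h_k$ form an essential cover with $k<n\exp(-15\sqrt{L\log L})$. Then $200kL^2<\eps n$. Let $N$, $f_i$ and $B$ be given by Proposition~\ref{prop:face}.

\smallskip\noindent\emph{The face.}
Since $N\ne\emptyset$, condition (E2) gives an $i_0$ with $v_{i_0}|_N\ne0$. By (E3), some vertex $x^*$ lies on no hyperplane other than $h_{i_0}$. Fix the coordinates outside $N$ to their values in $x^*$, and identify the resulting face with $\{\pm1\}^N$.

If $v_i|_N=0$, then $i\neq i_0$. On the face, $\ip{v_i,\cdot}$ then has the constant value $\ip{v_i,x^*}\ne\mu_i$. So $h_i$ misses the face. Every other $v_i|_N$ is active or lacunary. If it is active, write the equation of $h_i$ on the face as $\ip{f_i,x}=\mu_i'$.

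\smallskip\noindent\emph{The fractional point.}
For the active rows put $u_i=B^{-1/2}f_i$. These are unit vectors, and
\[
\sum_iu_iu_i^T=B^{-1/2}B^2B^{-1/2}=B .
\]
For $j\in N$ put $c_j=\eps^{-1/2}B^{1/2}e_j$, so that $\|c_j\|^2=B_{jj}/\eps\le1$. For $j\notin N$ put $c_j=0$.

Theorem~\ref{thm:plank} gives $w\in\R^N$ with $|\ip{u_i,w}-\mu_i'|\ge1$ for all active rows and $|\ip{c_j,B^{-1}w}|\le H$ for all $j$. (If there are no active rows, take $w=0$.) Then $y=B^{-1/2}w$ satisfies
\[
|\ip{f_i,y}-\mu_i'|\ge1\ \text{ for all active rows},\qquad
|y_j|=\sqrt\eps\,|\ip{c_j,B^{-1}w}|\le\tfrac14\ \text{ for all }j\in N .
\]

\smallskip\noindent\emph{The vertex.}
Let $A=\Id+L^2B$. Then $A_{jj}\le1+L^2\eps\le1+L^{-3}$. Since $f_i$ lies in the range of $B$, we also have $f_i^TA^{-1}f_i\le L^{-2}f_i^TB^{-1}f_i=L^{-2}$.

Round $y$ to a random vertex $x$ of the face by Lemma~\ref{lem:round}. By part (a), $x$ lies on any given hyperplane with an active row with probability at most $n^{-2}$. By part (b), the same holds for a lacunary row. Since $kn^{-2}<1$, some vertex of the face lies on none of $h_1,\dots,h_k$. This contradicts (E1). \qed

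\medskip
The theorem yields a Hall-type criterion for avoiding a family of linear equations.

\begin{cor}
For every $\gamma>0$ there is a constant $C_\gamma$ with the following property. Suppose that in a finite family of hyperplanes in $\R^n$, every nonempty subfamily $I$ involves more than $C_\gamma|I|^{1+\gamma}$ variables. Then some vertex of $\{\pm1\}^n$ lies on none of the hyperplanes.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, there is $C_\gamma$ such that $m\le C_\gamma e(m)^{1+\gamma}$ for all $m\ge1$. If the family covered the cube, a minimal subcover $I$ would be an essential cover of the cube on the $m$ variables that it involves. Then $m\le C_\gamma|I|^{1+\gamma}$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALS} R. Alweiss, Y. P. Liu and M. Sawhney, \emph{Discrepancy minimization via a self-balancing walk}, Proc. 53rd ACM STOC (2021), 14--20.

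\bibitem{ABM} I. Araujo, J. Balogh and L. Mattos, \emph{New lower bounds for essential covers of the cube}, arXiv:2209.00140.

\bibitem{Bang} T. Bang, \emph{A solution of the ``plank problem''}, Proc. Amer. Math. Soc. 2 (1951), 990--993.

\bibitem{BLM} S. Boucheron, G. Lugosi and P. Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{Klein} P. Klein, \emph{Finding the closest lattice vector when it's unusually close}, Proc. 11th ACM--SIAM SODA (2000), 937--941.

\bibitem{LR} N. Linial and J. Radhakrishnan, \emph{Essential covers of the cube by hyperplanes}, J. Combin. Theory Ser. A 109 (2005), 331--338.

\bibitem{MT} R. A. Moser and G. Tardos, \emph{A constructive proof of the general Lov\'asz local lemma}, J. ACM 57 (2010), Article 11.

\bibitem{SX} L. Sauermann and Z. Xu, \emph{Essential covers of the hypercube require many hyperplanes}, Combin. Probab. Comput., published online 2024; arXiv:2310.05775.

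\bibitem{SX2} L. Sauermann and Z. Xu, \emph{Nondegenerate hyperplane covers of the hypercube}, Electron. J. Combin. 33 (2026), no. 2, Paper 2.6.

\bibitem{Sax} D. Saxton, \emph{Essential positive covers of the cube}, J. Combin. Theory Ser. A 120 (2013), 971--975.

\bibitem{Xie} X. Xie, \emph{Slicing the hypercube requires $n^{8/9}$ hyperplanes}, arXiv:2612.14138 (2026); also listed as \emph{Slicing the hypercube requires $n^{1-o(1)}$ hyperplanes}.

\bibitem{YY} G. Yehuda and A. Yehudayoff, \emph{A lower bound for essential covers of the cube}, Combinatorica 44 (2024), 801--815.

\end{thebibliography}

\end{document}
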